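\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\CO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Hodge-$\D$ for surfaces with $p_g=1$]{The Hodge-$\D$-conjecture for Surfaces of Geometric Genus One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14C25, 14C30, 14C35, 14J60}
\keywords{Regulator, higher Chow group, surface of general type, twisted sheaf}

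\begin{abstract}
Consider a family of smooth projective complex surfaces with $p_g=1$ and nonconstant period map. We prove that the real regulator $\CH^2(X,1)\otimes\R\to H^{1,1}(X,\R)$ is onto for the general member $X$, and that the very general member has indecomposable $K_1$ of infinite rank. The Kodaira dimension and the irregularity are arbitrary, and the first statement is known to be false for $p_g=2$. Both results come from a local one: in a one-parameter family, and outside finitely many fibers, every divisor on a fiber bounds a higher Chow cycle on an \'etale neighborhood, up to torsion. The cycles are obtained by comparing two Brauer twists of a compactified Jacobian.
\end{abstract}

\maketitle

\section{Statement of results}

Let $X$ be a smooth projective complex surface. A class in $\CH^2(X,1)$ is represented by a sum $\xi=\sum(f_j,D_j)$ of rational functions on curves with $\sum\operatorname{div}(f_j)=0$. Up to a constant, Beilinson's real regulator \cite{Be} is
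$$
r_{2,1}:\CH^2(X,1)\to H^{1,1}(X,\R)^\vee\simeq H^{1,1}(X,\R),\qquad
r_{2,1}(\xi)(\omega)=\sum_j\int_{D_j}\omega\log|f_j|.
$$
One says that the Hodge-$\D$-conjecture holds for $X$ if $r_{2,1}\otimes\R$ is surjective.

If $p_g(X)=0$, constant functions suffice. Chen and Lewis \cite{CL1} established the conjecture for general $K3$ surfaces, Abelian surfaces and products of two elliptic curves. It fails for very general surfaces of degree $\ge5$ in $\mathbb P^3$ \cite{MS}. It also fails for the very general product of curves of genus $1$ and $2$ \cite{CL2}, where $p_g=2$. This leaves the question of whether the theorem of Chen and Lewis reflects the special geometry of $K3$ surfaces, or only their geometric genus. We show that the genus is enough.

\begin{thm}\label{A}
Let $\X\to S$ be a smooth projective family of surfaces with $p_g=1$ over a smooth connected complex variety. Assume that the period map of $H^2$ is not constant. Then the Hodge-$\D$-conjecture holds for the general fiber, in the real analytic Zariski topology.
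\end{thm}

This contains the Hodge-$\D$ theorem of \cite{CL1}. It also applies to surfaces of general type, such as those of Kynev--Catanese, Todorov and Catanese--Ciliberto (see \cite[\S9]{Mo} for families with nonconstant period map), and to every subfamily along which the period moves. Put $\CH^2_{\rm ind}(X,1)=\CH^2(X,1)/(\C^\times\cdot\Pic X)$.

\begin{thm}\label{B}
Under the same assumptions, $\CH^2_{\rm ind}(X_s,1)$ has infinite rank for very general $s\in S$.
\end{thm}

Indecomposable classes have been found on many particular families, for instance in \cite{CDKL,MaS,NS}. Those constructions start from special curves, often rational ones. A surface of general type is expected to contain only finitely many rational curves, so we need a different source of cycles. It is provided by the following result, whose proof takes up most of the paper.

\begin{thm}\label{C}
Let $\X\to B$ be a smooth projective family of surfaces with $p_g=1$ over a smooth complex curve. For all but finitely many $b\in B$, every divisor on $X_b$ has zero class in $\CH^2(\X_U)\otimes\Q$ for some \'etale neighborhood $U$ of $b$.
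\end{thm}

By localization, the divisor is then a boundary from $\CH^2(-,1)\otimes\Q$ of the generic fiber. This is the non-Archimedean form of the Hodge-$\D$-conjecture. Its $p$-adic analogue was studied for Abelian surfaces by Spiess \cite{Sp} and Sreekantan \cite{Sr}, and it fails for generic surfaces of degree $\ge 5$ \cite{AS}.

The proof has two ingredients. The first is that a line bundle with unusually many sections on a curve in a surface tends to come from the surface, because of Bogomolov's inequality. This idea is due to Lazarsfeld \cite{La} and Reider \cite{Re}. For sheaves twisted by a Brauer class, it gives a degeneracy locus that is empty until the Brauer class dies. The second ingredient is that the rational $K$-theory class of this locus does not depend on the Brauer class. A related statement for torsors under Abelian schemes is in \cite[Appendix A]{BMSY}; we need reducible and nonreduced curves as well. Moduli of sheaves also produce the Chow relations in the recent proof of Bloch's conjecture for $p_g=0$ \cite{O}. That work suggested looking in this direction, but we use none of its results.

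We do not treat every special fiber in Theorem \ref{A}, nor surfaces whose period cannot be deformed. In particular, the conjecture for arbitrary surfaces over number fields remains open.

\section{Notation}

As in \cite{CL1}, \emph{general} in Theorem \ref{A} means outside a proper closed real analytic subset of a dense Zariski open subset of $S$. \emph{Very general} means generic over a countable algebraically closed field of definition of the family. We write $K$ for the canonical class, $q$ for the irregularity, and $|\xi|$ for the length of a finite scheme $\xi$. N\'eron--Severi groups are taken modulo torsion. The Grothendieck groups of coherent sheaves and of perfect complexes, $G_0$ and $K^0$, are always tensored with $\Q$.

Let $N$ be a prime and $\alpha\in H^2(X,\mu_N)$. An \emph{$\alpha$-twisted sheaf} is a coherent sheaf of weight one on a $\mu_N$-gerbe of class $\alpha$ \cite{Li}. Such sheaves have rational Chern characters, and Riemann--Roch computes $\chi(E,F)$. There are two cases.

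If $\alpha$ is not the reduction of a divisor class, its Brauer class is nonzero, and all ranks are divisible by $N$. Every torsion-free twisted sheaf of rank $N$ is then stable.

If $\alpha$ is the reduction of $\wt v\in\NS(X)$, there is a twisted line bundle with $c_1=\wt v/N$. A twisted sheaf of rank $r$ then has $c_1\in r\wt v/N+\NS(X)$.

Put $\Delta(E)=c_1(E)^2-2\operatorname{rk}(E)\ch_2(E)$. Bogomolov's inequality $\Delta(E)\ge0$ holds for slope semistable twisted sheaves, as one sees on a Galois cover trivializing the gerbe. For an extension $E$ of $E''$ by $E'$, with positive ranks $r=r'+r''$,
\begin{equation}\label{disc}
\frac{\Delta(E)}r=\frac{\Delta(E')}{r'}+\frac{\Delta(E'')}{r''}
-\frac{r'r''}{r}\Big(\frac{c_1(E')}{r'}-\frac{c_1(E'')}{r''}\Big)^2 .
\end{equation}
For a twisted line bundle $A$ we have $\Delta(I_\xi A)=2|\xi|$.

\section{The regulator in a family}

The regulator of an algebraic family of cycles is a real analytic section of the bundle with fibers $H^{1,1}(X_s,\R)$ \cite[Corollary 4.2]{CL1}. We recall its behavior at a boundary.

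\begin{prop}\label{log}
Let $\X\to U$ be a smooth projective family of surfaces over a curve, and let $t$ be a coordinate at $b\in U$. Suppose that $\sum\operatorname{div}(f_j)=\gamma$ is supported on $X_b$, where the $f_j$ are rational functions on surfaces $S_j\subset\X$. For $s\ne b$ near $b$, let $\xi_s$ be the restriction of $\sum(f_j,S_j)$ to $X_s$. Then
$$\lim_{s\to b}\frac{r_{2,1}(\xi_s)}{\log|t(s)|}=[\gamma].$$
\end{prop}

\begin{proof}
Vertical $S_j$ do not affect $[\gamma]$. Resolve the others so that $\operatorname{div}(f_j)$ and the fiber over $b$ have normal crossings. Then $\log|f_j|=\sum m_i\log\|\sigma_i\|+O(1)$, where $\sigma_i$ defines a component $E_i$. Integrate over the fiber at $s$ against a continuous family of closed $(1,1)$-forms $\omega_s$. A horizontal $E_i$ gives a bounded term. Suppose that $E_i$ has multiplicity $a_i$ in the special fiber. Then $\log\|\sigma_i\|/\log|t|$ is bounded, and it tends to $1/a_i$ near general points of $E_i$ and to $0$ near general points of the other components. So $E_i$ contributes $m_i\int_{E_i}\omega_b$ to the limit.
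\end{proof}

\section{Basic strategy for Hodge-$\D$ when $p_g=1$}

Let $v$ be a divisor class on $X_b$ which does not deform. Modulo $N$ it defines a Brauer class $\alpha$ that has order $N$ on the generic fiber and dies on $X_b$. We choose a second class $\alpha'$ with the same square which does not die. We then construct twisted bundles $V,V'$ of rank $N$ with the same Chern character, and a linear system of curves on which both gerbes are trivial.

Let $F$ run through the twisted compactified Jacobians of these curves. For a suitable degree, $\Hom(V',F)$ is always zero. On the other hand, $\Hom(V,F)\ne0$ exactly when $F$ is the restriction of one of finitely many twisted line bundles on $X_b$. The two degeneracy classes agree, so the second one vanishes too. An excess intersection calculation identifies it with a nonzero multiple of $v$, modulo classes that deform. That calculation is where $p_g=1$ is essential.

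Controlling the degeneracy locus requires all new divisor classes on $X_b$ to be long. This accounts for the finitely many exceptions in Theorem \ref{C}.

\section{Twisted sheaves on a special fiber}

\subsection{Choices over the base}\label{fixed}
To prove Theorem \ref{C}, we may replace $B$ by any connected \'etale $B$-scheme. So finitely many objects and identities on the geometric generic fiber may be assumed to extend over $B$.

Fix a relatively very ample $H$, and put $\deg x=x\cdot H/\sqrt{H^2}$. Let $\Lambda$ be the N\'eron--Severi group of the geometric generic fiber, represented by line bundles on $\X$. Let $\Lambda^\perp$ be its orthogonal complement in $H^2(X_b,\Z)/\text{torsion}$. Fix a prime $N>100$ dividing neither the discriminant of $\Lambda$ nor the order of the torsion in $H^2(X_b,\Z)$. Then
$$H^2(X_b,\mu_N)=\Lambda/N\oplus\Lambda^\perp/N.$$
Put $c_0=100(\deg K+\deg H)$, noting that $\deg K\geq0$. As $\alpha$ runs over the nonzero elements of $\Lambda^\perp/N$, we choose the following.

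\smallskip
(a) \emph{A gerbe of class $\alpha$, and a twisted bundle $W_\alpha$ of rank $N$ with trivial determinant.} A bundle of rank $N$ exists because period equals index on surfaces \cite{dJ}. Its determinant is corrected by an elementary modification along a smooth curve and a twist by a multiple of $H$.

Put $z_\alpha=c_2(W_\alpha)$. If $\wt\alpha$ is an integral lift of $\alpha$, then $\ch(W_\alpha)e^{-\wt\alpha/N}$ is the Chern character of a topological vector bundle. Hence $z_\alpha\equiv-\frac{N-1}{2N}\wt\alpha^2$ modulo $\Z$, numerically. So $z_\alpha-z_{\alpha'}$ has integral degree if $\alpha^2=\alpha'^2$ in $\Z/N$.

\smallskip
(b) \emph{A finite flat cover $\nu:\wt\X\to\X$, smooth over $B$, with trivializations of all the gerbes} \cite{KV}. The pullback $\wt E$ of a twisted sheaf $E$ is thus an ordinary sheaf.

\smallskip
(c) \emph{A smooth relative curve $C\in|NjH|$ with $\deg C\ge4N^3c_0$}, whose generic fiber supports representatives of all the $z_\alpha$. Since $\alpha\cdot C=0$, we may trivialize the gerbes on $C$. When $\alpha^2=\alpha'^2$, we choose a line bundle $\Xi_{\alpha\alpha'}$ on $C$ whose class pushes forward to $z_\alpha-z_{\alpha'}$ in $\CH^2(\X)\otimes\Q$. This is possible because the Jacobian of the geometric generic fiber of $C$ is divisible.

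\smallskip
(d) \emph{Exact sequences}
$$0\to W_\alpha^-\to W_\alpha^+\xrightarrow{e_0}\Theta_0\to0,\qquad W_\alpha^+=W_\alpha(jH),$$
where $\Theta_0$ is a line bundle on $C$ with $H^1(C_b,(W^+_\alpha)^\vee\otimes\Theta_0)=0$ for all $b$. The sheaf $W_\alpha^-$ is locally free with $c_1=0$.

\smallskip
By a \emph{fixed bundle} on $X_b$ we mean the restriction of one of finitely many bundles on $\X$ built from these data.

\subsection{The Picard lattice}\label{lattice}
For $x\in\NS(X_b)\otimes\R$, let $x_\perp$ and $x^t$ be its projections to $H^\perp$ and to $\Lambda^\perp\otimes\R$. On the negative definite space $H^\perp$ write $|u|^2=-u^2$. Put $\Gamma_b=\{x^t:x\in\NS(X_b)\}$. Assume that $\Gamma_b\neq0$, and let $\rho_b$ be the least length of a nonzero vector in it.

Only finitely many $b$ have $\rho_b$ below a given bound. Indeed, such a fiber has a class $x\notin\Lambda\otimes\Q$ with $x\cdot H$ and $x^2$ bounded. Line bundles with such invariants form a bounded family, and a component dominating $B$ has its class in $\Lambda$.

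\emph{From now on $\rho_b$ is large.} The symbols $O$ and $o$ refer to $\rho_b\to\infty$. Their constants depend only on \S\ref{fixed} and on the constants in the hypotheses. We work on $X_b$ unless we say otherwise.

The lattice $\Gamma_b$ is generated by the vectors $v\neq0$ such that
\begin{equation}\label{vor}
|v\cdot w|\le|w|^2\quad\text{for all }w\in\Gamma_b,
\end{equation}
since any other nonzero vector is a sum of two shorter ones. Fix such a $v$, and put
$$\lambda=v/N,\qquad R=|\lambda|\ge\rho_b/N.$$
By \eqref{vor}, for $w\in\Gamma_b$ and $0<r<N$ we have
\begin{equation}\label{short}
|\lambda+w|^2\ge R^2+\tfrac12|w|^2,\qquad |r\lambda+w|\ge\min(r,N-r)R .
\end{equation}

Choose $\wt v\in\NS(X_b)\cap\Lambda^\perp$ congruent to $v$ modulo $N\Gamma_b$, and let $\alpha$ be its reduction modulo $N$. It is nonzero, since $v\notin N\Gamma_b$. Choose also $\alpha'\in\Lambda^\perp/N$ with
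\begin{equation}\label{twin}
\alpha'^2=\alpha^2,\qquad \alpha'\notin\NS(X_b)/N.
\end{equation}
This can be done because $\Lambda^\perp/N$ is a nondegenerate quadratic space of dimension $\ge3$, so no level set of its form lies in a hyperplane. We drop $\alpha$ from the notation for $W_\alpha$ and $W_\alpha^\pm$.

A \emph{twisted class} is an element $x\in\wt v/N+\NS(X_b)$. It satisfies $x\cdot H\in\Z$. Writing $x_\perp=\lambda+u$, we get from \eqref{short}
\begin{equation}\label{square}
x^2\le(\deg x)^2-R^2-\tfrac12|u|^2 .
\end{equation}
Call $x$ \emph{critical} if $\deg x=R+O(1)$ and $x^2\ge-O(R)$. Then $|u|=O(\sqrt R)$ and $x^2=O(R)$.

An integral curve $D$ of degree $d$ has $D^2\ge-2-K\cdot D\ge-O(d)$, so $|D_\perp|\le d+O(1)$. If $D^t\ne0$, this forces $d\ge\rho_b-O(1)$. Adding up components, we find that every effective $D$ of degree $d$ satisfies
\begin{equation}\label{eff}
|D_\perp|=O(d),\qquad |D^t|\le(1+o(1))d,\qquad D^t=0\ \text{ if }d=O(1).
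\end{equation}
Together with \eqref{vor}, this gives
\begin{equation}\label{int}
|x\cdot D-Rd|\le 2d^2/N+O(d\sqrt R)\qquad\text{for critical }x .
\end{equation}

For a twisted line bundle $A$ of class $x$, put
$$\chi(x)=\chi(W^-,A)=\tfrac N2(x^2-K\cdot x)+\text{const}.$$
Translating by $\Lambda$, we find a twisted class with $|u|=O(1)$ and degree $\delta=R+c$, where $c_0\le c\le1.01c_0$. Call a twisted class \emph{optimal} if it maximizes $\chi$ among the classes of degree $\delta$. By \eqref{square}, an optimal class $a$ has $|u|=O(1)$. Therefore
\begin{equation}\label{opt}
a^t=\lambda,\qquad \chi(x)\le\chi(a)+NRd+O(1)\quad\text{if }\deg x=\delta+d,\ d=O(1).
\end{equation}
Put $m=\chi(a)+q-1$. Then $0.99NcR\le m\le NcR+O(1)$.

Finally, choose a multiple $L$ of $H$ whose degree $\ell$ satisfies
\begin{equation}\label{ell}
\sigma:=(N-1)\ell-2N\delta\in[2N^2c,\,3N^2c].
\end{equation}
Thus $\ell=2R+2R/(N-1)+O(1)$.

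\subsection{Subsheaves and quotients}

\begin{lem}\label{sub}
A subsheaf $S$ of rank $0<r<N$ of a fixed $\alpha$-twisted bundle has $\deg S\le-(1-o(1))\min(r,N-r)R$. In particular, its slope is at most $-(2-o(1))R/(N-2)$ if $r\le N-2$.
\end{lem}

\begin{proof}
The line bundle $(\det S)^N$ maps nontrivially to a fixed untwisted bundle. So $j'H-Nc_1(S)$ is effective for a fixed $j'$. Since $c_1(S)^t\in r\lambda+\Gamma_b$, the claim follows from \eqref{short} and \eqref{eff}.
\end{proof}

\begin{lem}\label{quot}
Let $E$ be a rank $N$ subsheaf of a fixed $\alpha$-twisted bundle, with $c_1(E)=0$. Let $E\to I_\xi A$ be a surjection, where $x=c_1(A)$ has degree $\le R+O(1)$. Then $\deg x>0$ and
$$|\xi|\le\frac{N}{2(N-1)}x^2+\frac{\Delta(E)}{2N}.$$
Hence $x$ is critical if $\Delta(E)=O(R)$, and $\deg x\ge R-o(1)$ if $\Delta(E)=O(1)$.
\end{lem}

\begin{proof}
By Lemma \ref{sub}, the kernel has negative degree and is semistable. Apply Bogomolov's inequality and \eqref{disc}, and then \eqref{square}.
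\end{proof}

Since $\deg(jH)\ge4N^2c_0$, the case $E=W$ gives
\begin{equation}\label{plus}
\Hom(W^+,A)=0\qquad\text{if }\deg A\le R+4Nc .
\end{equation}

\subsection{A vanishing theorem}
The next lemma is an instance of Reider's method.

\begin{lem}\label{van}
Let $A$ have critical class $x$, and let $\xi$ be a finite subscheme. Assume that $|\xi|+R\le0.45(x-K)^2$, and that $|\xi\cap D|\le0.9R\deg D$ for all effective $D$. Then $\Ext^i(W^-,I_\xi A)=0$ for $i=1,2$.
\end{lem}

\begin{proof}
The case $i=2$ follows from duality and Lemma \ref{sub}. If the case $i=1$ fails, duality gives a nonsplit extension
$$0\to W^-\to G\to I_\xi A(-K)\to0.$$
Put $y=x-K$. By \eqref{disc}, $\Delta(G)<0$. Let $S$ be the maximal destabilizing subsheaf, of slope $>\deg y/(N+1)$. The sheaf $S\cap W^-$ cannot have rank $N$. If its rank were strictly between $0$ and $N$, Lemma \ref{sub} would give $\deg S\le o(R)$. So $S$ projects isomorphically onto some $I_{\xi'}A(-K-D)$, with $D\ge0$ and $d=\deg D<\frac N{N+1}\deg y$.

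If $D=0$, the extension splits off a finite set, and hence splits. So $d>0$. By Lemma \ref{sub}, subsheaves of $G/S$ of lower rank have degree at most $d-(1-o(1))R<0$. Thus $G/S$ is semistable. The inequality $\Delta(G/S)\ge0$ and \eqref{int} yield
$$|\xi\cap D|\ge|\xi|-|\xi'|\ge y\cdot D-\tfrac{N+1}{2N}D^2-O(1)\ge d\big(R-0.6d-O(\sqrt R)\big).$$
Since $d\leq R$ and $|\xi|=O(R)$, we get $d=O(1)$. Then $|\xi\cap D|>0.9Rd$, contrary to assumption.
\end{proof}

Let $\Sigma(x,n)$ be the variety of quotients $W^-\to I_\xi A$ with $c_1(A)=x$ and $|\xi|=n$.

\begin{lem}\label{dim}
Let $x$ be critical. If $x^2\ge cR$, then
$$\dim\Sigma(x,n)\le\chi(x)+q-1-(N/2+2)n.$$
If $x^2<cR$, then $\dim\Sigma(x,n)\le0.6NcR$.
\end{lem}

\begin{proof}
In the second case, add a positive multiple of $H$ to $x$ so that its square lies between $cR$ and $1.03cR$. Lemma \ref{van} with $\xi=\emptyset$ then bounds $\dim\Hom(W^-,A)$ as required.

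In the first case, take a point of $\Sigma(x,n)$ and a subscheme $\xi_1\subset\xi$ of length $n_1=\lceil0.6n\rceil$. By Lemma \ref{quot}, $n_1\le0.4x^2$. By the choice of $c_0$, it follows that $n_1+2R\le0.45(x-K)^2$. We claim that
$$\dim\Ext^1(W^-,I_{\xi_1}A)\le n_1.$$

Choose $D\ge0$ maximizing $|\xi_1\cap D|-0.9R\deg D$. Then $\deg D=O(1)$. Let $\xi_2$ be the scheme residual to $D$ in $\xi_1$. For effective $D'$ we have
$$|\xi_2\cap D'|=|\xi_1\cap(D+D')|-|\xi_1\cap D|\le0.9R\deg D'.$$
Also $|\xi_2|\le n_1-0.9R\deg D$. By \eqref{int}, Lemma \ref{van} applies to $A(-D)$ and $\xi_2$. This proves the claim if $D=0$.

If $D\ne0$, the quotient $I_{\xi_1}A/I_{\xi_2}A(-D)$ contains, with finite colength, the image of $W^-|_D\to A|_D$. So the dimension in question is at most $h^1(D,\mathcal End\,W^-)=O(1)$, while $n_1\ge0.9R\deg D$. The claim follows.

Consequently $\dim\Hom(W^-,I_{\xi_1}A)\le\chi(x)-(N-1)n_1$. The pair $(A,\xi_1)$ depends on $q+2n_1$ parameters, and $(N-3)n_1\ge(N/2+2)n$.
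\end{proof}

\section{Construction of the bundles $V$ and $V'$}

We now impose $m$ general conditions on the maps out of $W^-$, so that only finitely many of the relevant quotients survive. The use of general elementary modifications for this purpose is familiar from \cite{GH}.

Choose a general set $Z=\{p_1,\dots,p_m\}\subset C$, put $\Theta=\Theta_0(Z)$, and choose a general $e_1:W^+\to\Theta$. By (d), the values $e_1(p_i)$ can be prescribed freely. Let
$$\mathbf V=\ker(e_0+\tau e_1:W^+\to\Theta)\qquad\text{on }X_b\times\mathbb A^1_\tau .$$
This sheaf is flat over $\mathbb A^1$. Its general fiber $V_\tau$ is locally free, with $c_1=0$ and $\ch_2=\ch_2(W^-)-m$. Near $(p_i,0)$, the image of $e_0+\tau e_1$ is the ideal of that point in $C\times\mathbb A^1$. Hence
$$V_0=\{w\in W^-:\ e_1(w)(p_i)=0\text{ for all }i\}.$$

The dual of (d) is $0\to(W^+)^\vee\to(W^-)^\vee\xrightarrow{\phi}\Theta_0^{-1}(C)\to0$. Likewise, $e_0+\tau e_1$ is the class of an extension $\mathbf U$ of $\Theta^{-1}(C)$ by $(W^+)^\vee$. This extension is flat over $\mathbb A^1$, its dual is $\mathbf V$, and
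$$U_0=\{s\in(W^-)^\vee:\ \phi(s)|_Z=0\}.$$
By \eqref{plus}, $\phi(s)\neq0$ for every nonzero $s:W^-\to A$ with $\deg A\le R+4Nc$.

Put $V=V_\tau$ for general $\tau$. Let $V'$ be the kernel of any surjection $W^+_{\alpha'}\to\Theta\otimes\Xi_{\alpha\alpha'}$; one exists since $m$ is large. By (c), $V$ and $V'$ have the same Chern character, and $\Delta(V)=2Nm+O(1)$.

\begin{lem}\label{res}
Let $P$ be one of $V$, $V_0$, $V'$, $\bigwedge^2V$, or $\bigwedge^2V_0$ modulo torsion. If $G$ is a quotient of $P$ of dimension one with $\deg G=O(1)$, then $\ch_2(G)\ge-R\deg G/(2N)$.
\end{lem}

\begin{proof}
By Grothendieck's lemma \cite[1.7.9]{HL}, a one-dimensional quotient of bounded degree of a fixed bundle has $\ch_2\ge-O(1)$. There is a fixed bundle $P^+$ with $P^+(-4C)\subset P\subset P^+$, and $\ch_2(P)\ge-Nm$. If $C$ is not in the support of $G$, then $P^+(-4C)\to G$ has finite cokernel, and we are done. Otherwise, apply Grothendieck's lemma to $P^+/\ker(P\to G)$. This gives
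$$\ch_2(G)\ge-Nm-O(1)\ge-R\deg C/(2N).\qedhere$$
\end{proof}

For a twisted sheaf $Q$ of rank one with $c_1=x$ and $\ch_2=x^2/2-n$, define
$$\eps(Q)=n-(\deg x-\delta)\ell .$$

\begin{lem}\label{tors}
Let $Q$ be a rank one quotient of $V$ or $V_0$ of degree $\le R+O(1)$. Let $G$ be its torsion subsheaf, and $D=c_1(G)$. Then $c_1(Q)$ and $c_1(Q/G)$ are critical, $\deg D=O(1)$, and
$$\eps(Q/G)\ge\eps(Q)+R\deg D/N .$$
Moreover $\eps(Q/G)>\eps(Q)$ if $G\ne0$.
\end{lem}

\begin{proof}
Write $Q/G=I_\xi A$, of class $x$. The first assertions follow from Lemma \ref{quot}. A direct calculation gives
$$\eps(Q/G)-\eps(Q)=\ch_2(G\otimes A)-2x\cdot D-D^2/2+\ell\deg D .$$
If $D=0$, this is the length of $G$. In general, the Koszul complex of the map to $A$ gives a map from $\bigwedge^2V$ (or $\bigwedge^2V_0$ modulo torsion) to $G\otimes A$ with finite cokernel. By Lemma \ref{res} and \eqref{int}, the right side is at least $\big(\frac2{N-1}-\frac1{2N}-o(1)\big)R\deg D$.
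\end{proof}

\begin{prop}\label{BN}
{\rm(i)} A rank one quotient $Q$ of $V$ with $\deg Q\le R+4Nc$ and $\eps(Q)\ge0$ is a line bundle of optimal class.

{\rm(ii)} Such quotients exist and are finite in number. If $V\to A$ is one of them, with kernel $J$, then $H^0(J^\vee\otimes A)=0$.
\end{prop}

\begin{proof}
(i) An optimal line bundle has $\eps=0$. So by Lemma \ref{tors} it suffices to treat torsion-free $Q$. These have finitely many numerical types. As $\tau$ is general, $Q$ spreads out over a finite extension of $\C[[\tau]]$, as the image of a map from $\mathbf V$ to a line bundle. We scale this map so that it is nonzero on the special fiber.

The image is flat. Its special fiber $Q_0$ is a quotient of $V_0$ with $\eps(Q_0)\ge0$. Let $Q''$ be $Q_0$ modulo torsion, of class $x$ and colength $n''$, and let $D$ be the divisor of the torsion. The map $V_0\to Q''$ extends to $W^-$ and defines a point $s\in\Sigma(x,n)$. Here $n''=n+k$, where $k$ counts the points $p_i$ at which $s(V_0)\ne s(W^-)$.

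We count the data $(Z,e_1|_Z)$ that are compatible with a given pair $(s,D)$. Let $\sigma_D$ be an equation of $D$. The limit map $\sigma_Ds$ is a section of a twist of $U_0$. So $Z$ lies in the zero set of $\phi(\sigma_Ds)\ne0$, and there are finitely many choices for $Z$.

Next, $s(V_0)\neq s(W^-)$ at $p_i$ only if $e_1(p_i)$ annihilates the image of $\ker s$ in the fiber of $W^+$. An ideal of colength $l$ at $p_i$ has at most $l+1$ generators, and $W^-\to W^+$ has corank one at $p_i$. So this imposes at least $N-2-l$ conditions on $e_1(p_i)$, and at least $(N-2)k-n$ conditions in all. Since $(Z,e_1|_Z)$ is general, we must have
$$m\le\dim\Sigma(x,n)-\max\big(0,(N-2)k-n\big)+\gamma .$$
Here $\gamma=O(1)$ is the number of parameters for $D$, and $\gamma=0$ if $D=0$.

By Lemma \ref{dim}, $x^2\geq cR$ and
\begin{equation}\label{count}
(N/2+1)n''\le\chi(x)-\chi(a)+\gamma .
\end{equation}
Put $d=\deg x-\delta$, an integral multiple of $1/\deg H$. By \eqref{opt}, the right side is at most $NRd+O(1)$, so $d\ge0$. Since $\eps(Q'')\ge0$, we have $n''\ge d\ell\ge2Rd$. Hence $n''=O(1)$ and $d=0$. Now $\eps(Q'')=O(1)$, so $D=0$ by Lemma \ref{tors}. Then \eqref{count} shows that $x$ is optimal and $n''=0$. Finally $0\le\eps(Q)\le\eps(Q'')=0$, so $Q$ is a line bundle of class $x$.

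(ii) Let $\mathbb P$ parametrize the pairs $(A,[s])$, where $A$ has optimal class and $s:W^-\to A$ is nonzero. By Lemma \ref{van}, it is a projective bundle over finitely many copies of $\Pic^0(X_b)$, of pure dimension $m$. The same lemma shows that each $\mathcal Hom(W^-,A)$ is globally generated.

For $p\in X_b$, let $\zeta_p$ be the fiber at $p$ of the target of the universal map $s$. These line bundles on $\mathbb P$ are numerically equivalent to each other. They have positive degree on every curve. Otherwise, along some curve each $s(p)$ would be either identically zero, or nowhere zero with constant direction. The maps $s$ on that curve would then share their kernel and their zero set, which leaves only finitely many possibilities.

The condition $\phi(s)(p_i)=0$ is the vanishing of a section of $\zeta_{p_i}$. So the subscheme $\{\phi(s)|_Z=0\}$ of $\mathbb P$ is nonempty. The incidence variety in $\mathbb P\times C^m$ defined by these conditions is finite flat over $\mathbb P$, and generically \'etale by Bertini's theorem. It is therefore reduced of pure dimension $m$. So for general $Z$ our subscheme is finite and reduced.

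This subscheme is the fiber at $\tau=0$ of the proper scheme of triples $(\tau,A,[s])$ with $0\neq s\in H^0(U_\tau\otimes A)$. We have $H^2(U_0\otimes A)=0$ and $\chi(U_0\otimes A)=1-q$. Hence that scheme has dimension at least $1$ at each point over $\tau=0$, and so it is finite \'etale near $\tau=0$. Thus for $V$ the scheme of pairs $(A,[s])$ is nonempty, finite and reduced. The image of each $s$ has $\eps\ge0$, so $s$ is onto by (i). The tangent space at such a point is $H^0(J^\vee\otimes A)$.
\end{proof}

\section{Twisted compactified Jacobians}

Let $U$ be an \'etale neighborhood of $b$, which we shrink freely. Extend the $p_i$ to sections of $C$, and extend the surjections defining $V$ and $V'$. This gives bundles on $\X_U$. By (c), $\ch(V)=\ch(V')$ in $\CH^*(\X_U)\otimes\Q$; in codimension three this holds because any zero-cycle becomes trivial after shrinking $U$. In particular,
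\begin{equation}\label{same}
[\wt V]=[\wt V']\quad\text{in }K^0(\wt\X_U).
\end{equation}

\subsection{The family of curves}
We consider sheaves $F$ with the numerical invariants of $A|_D$, where $A$ is optimal and $D\in|L|$. Thus
\begin{equation}\label{slope}
c_1(F)=L,\qquad \frac{\ch_2(F)}\ell=\delta-\frac\ell2=-\frac{\ell}{2N}+O(1)=-\frac R{N-1}+O(1).
\end{equation}
By \eqref{ell},
\begin{equation}\label{neg}
\Delta([V]-[F])=\Delta(V)-\sigma\ell\le-R .
\end{equation}
Let $g$ be the arithmetic genus of $D$, and put $r=-\chi(V,F)$. Then
$$r-g+1=\tfrac12\big(\sigma\ell+(N-1)K\cdot L\big),$$
which is positive and $O(R)$. Choose a general linear subspace $T_b\subset|L|$ of this dimension. Extend it to a family of linear systems $T\to U$, with universal curve $\D\to T$.

Restriction to hyperplane sections shows that an effective divisor of degree $d$ has $h^0\le d^2/2+O(d+1)$. So the members of $|L|$ that split into divisors of degrees $d$ and $\ell-d$ have codimension at least $d(\ell-d)-O(\ell)$. It follows that each member of $T$ is the sum of one integral \emph{main} component and a \emph{minor} part of degree $O(1)$.

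By \eqref{eff}, $\alpha$ and $\alpha'$ have degree zero on every component of every member of $T_b$. By proper base change, after shrinking $U$, \emph{both gerbes are trivial on $\D$ \'etale locally over $T$}.

For a sheaf $G$ of dimension one, put $\mu(G)=(\ch_2(G)-K\cdot c_1(G)/2)/\deg G$. Let $F$ be a pure twisted sheaf with invariants \eqref{slope}, whose cycle is a member of $T$. Following Esteves \cite{Es}, call $F$ \emph{stable} if the following holds for nonzero sheaves supported on the minor part: subsheaves of $F$ have $\mu\le\mu(F)$, and pure quotients have $\mu>\mu(F)$.

Locally on $T$, trivialize the gerbe and choose a section $P$ of $\D$ through smooth points of the main components. Since $\mu(F)<0$, our condition is equivalent both to stability and to semistability for the polarization $kH+P$, $k\gg0$. Take the reduced closure, in Simpson's projective moduli space \cite{Si}, of the locus of line bundles on smooth members. These closures do not depend on $P$, and they are preserved by tensoring with torsion line bundles. So they glue to proper algebraic spaces
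$$M\to T\quad\text{for }\alpha,\qquad M'\to T\quad\text{for }\alpha'.$$
They are smooth over $T$ at all line bundles. A universal sheaf $F$ exists on a $\mathbb G_m$-gerbe over each, and sheaves of weight zero descend from that gerbe.

If $A$ is optimal and $D\in T_b$, then $A|_D$ lies in $M$. Indeed, its minor pure quotients have $\mu=R+O(1)$, and its minor subsheaves have $\mu\le R-\ell+O(1)$.

\subsection{The degeneracy locus}

\begin{prop}\label{locus}
For $F\in M'_b$ we have $\Hom(V',F)=0$. For $F\in M_b$, a nonzero map $V\to F$ is the restriction to some $D\in T_b$ of one of the quotients $V\to A$ of Proposition \ref{BN}.
\end{prop}

\begin{proof}
In either case, let $E$ and $G$ be the kernel and the image of a nonzero map. By stability, \eqref{slope} and Lemma \ref{res}, $G$ is not supported on the minor part. So $c_1(G)=L_1=L-L_2$, with $L_2\ge0$ minor of degree $d$. Stability gives $\ch_2(F/G)\ge-d\ell/(2N)-O(1)$. Hence, by \eqref{neg},
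$$\Delta(E)\le\Delta([V]-[F])-d\ell+O(1)<0 .$$
For $\alpha'$ this is impossible, because $E$ is stable by \eqref{twin}.

For $\alpha$, let $S\subset E$ be the maximal destabilizing subsheaf. Its slope exceeds $-\ell/N=-2R/(N-1)+O(1)$, so it has rank $N-1$ by Lemma \ref{sub}. Put $Q=V/S$, of class $x$. The sheaf $E/S$ is torsion-free of rank one, with class $x-L_1$ and some colength $n'$. By \eqref{disc}, the class $y=\frac{N-1}NL_1-x$ has positive degree and positive square. As $|y^t|\ge R$, we get $\deg y>R$. Thus $\deg x\le R+4Nc$ by \eqref{ell}.

The sequence $0\to E/S\to Q\to G\to0$ gives
$$\eps(Q)=n'+\ch_2(F/G)+(L-x)\cdot L_2-L_2^2/2 .$$
If $L_2\ne0$, this is positive by \eqref{int}, since $x$ is critical by Lemma \ref{tors}. If $L_2=0$, it is $n'$ plus the length of $F/G$. By Proposition \ref{BN}, $Q$ is an optimal line bundle $A$, and $\eps(Q)=0$. So $G=F$ and $n'=0$, which means that $F=A|_D$.
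\end{proof}

The scheme structure of this locus is controlled by one more vanishing.

\begin{lem}\label{flip}
For $0\to J\to V\to A\to0$ as in Proposition \ref{BN}, we have $H^i(J^\vee\otimes A(-L))=0$ for $i=0,1$.
\end{lem}

\begin{proof}
The case $i=0$ follows from Proposition \ref{BN}(ii). Let
$$0\to A(-L)\to E\to J\to0$$
be an extension. By \eqref{neg}, $E$ is unstable. Let $S$ be its maximal destabilizing subsheaf, of slope $>-\ell/N$. It is not $A(-L)$, whose degree is less than $-R$. If it strictly contained $A(-L)$, Lemma \ref{sub} would give $\deg S\le-\ell+o(R)$, which is too small for a sheaf of rank $\le N-1$. So $S$ embeds in $J$, and it has rank $N-1$ as before.

Put $D=c_1(J/S)$. By \eqref{disc}, the class $\frac{N-1}NL-c_1(A)-D$ has positive degree and positive square. So its degree exceeds $R$, and $\deg D=O(1)$. Since $E/S$ is torsion-free of rank one, $J/S$ embeds in $A(-L+D)|_D$. If $D\neq0$, then $(J/S)\otimes A$ is a quotient of $\bigwedge^2V$ with
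$$\ch_2\le(2c_1(A)-L)\cdot D+D^2/2=-\big(\tfrac{2}{N-1}-o(1)\big)R\deg D .$$
This contradicts Lemma \ref{res}. Hence $D=0$, $S=J$, and the extension splits.
\end{proof}

Let $Y\to M$ be the space of pairs $(F,[s])$ with $0\ne s:V\to F$. It is proper over $U$. Let $\mathcal Q\to U$ be the relative scheme of line bundle quotients of $V$ with the degree and Euler characteristic of an optimal class. Its generic fiber is empty, since $\alpha$ has a nonzero Brauer class on the geometric generic fiber. Its fiber over $b$ is nonempty, finite and reduced. After shrinking $U$, therefore,
$$\mathcal Q=\coprod_i\operatorname{Spec}\C[t]/(t^{k_i}),\qquad k_i\ge1 .$$
We write $V\to A_i$ for the corresponding quotients on $X_b$, and $J_i$ for their kernels.

\begin{prop}\label{scheme}
After shrinking $U$, the space $Y$ is a nonempty disjoint union of some of the schemes $Y_i=\operatorname{Spec}\C[t]/(t^{k_i})\times_UT$.
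\end{prop}

\begin{proof}
Restriction to curves gives a map $\mathcal Q\times_UT\to Y$ over $T$. By Proposition \ref{locus} it is onto over $b$, and near that fiber $Y$ is open in the relative Quot scheme of $V|_\D$. On relative tangent and obstruction spaces it induces
$$H^p(X_b,J_i^\vee\otimes A_i)\to H^p(D,J_i^\vee\otimes A_i),\qquad p=0,1.$$
By Lemma \ref{flip}, these maps are bijective and injective respectively. So the map is \'etale. On each $Y_i$ it is also a closed immersion, because $Y_i\to T$ is one. The rest of $Y$ is proper over $U$ and misses the fiber over $b$.
\end{proof}

\subsection{Independence of the twist}

\begin{lem}\label{dev}
Let $\mathcal Z$ be a scheme of finite type over $\C$. Let $\mathcal G$ be an \'etale sheaf of $\Z/N$-modules acting linearly on a coherent sheaf $\mathcal F$, and let $\mathcal T$ be a $\mathcal G$-torsor. Then the twisted form $\mathcal F^{\mathcal T}$ has the same class as $\mathcal F$ in $G_0(\mathcal Z)$.
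\end{lem}

\begin{proof}
The defect $[\mathcal F^{\mathcal T}]-[\mathcal F]$ is additive in $\mathcal F$ and commutes with finite pushforward. By d\'evissage, we may assume that $\mathcal Z$ is integral and that the defect vanishes on torsion sheaves. It then depends only on the generic stalk with its action, because two stable lattices in that stalk both lie in their sum.

After a finite extension of the function field, the generic stalk is a sum of characters of $\mathcal G$. On the normalization $f:\mathcal Z'\to\mathcal Z$ in this extension, the characters extend to homomorphisms $f^*\mathcal G\to\mu_N$. Let $\mathcal F'$ be the corresponding sum of copies of $\CO_{\mathcal Z'}$. Its twisted form is a sum of torsion line bundles, so its defect is zero. The generic stalk of $f_*\mathcal F'$ is a sum of $\deg f$ copies of that of $\mathcal F$, and the lemma follows.
\end{proof}

Choose a relatively very ample curve $C'\subset\wt\X_U$ with integral fibers, of degree so large that $\wt\D\cap C'$ is finite over $T$. Here $\wt\D$ is the inverse image of $\D$ under $\nu$. Let $p$ denote projection to the moduli space or its gerbe, and put $\mathcal B=(p_*(\wt F|_{C'}))^\vee$. This is a vector bundle of positive rank and weight $-1$. With $n=r+1$, define
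$$\Phi=R\mathrm{pr}_{\wt\X*}\Big(\wt F\otimes\Sym^nRp_*(V^\vee\otimes F)\otimes\mathcal B^{\otimes(n+1)}\Big)\in G_0(\wt\X_U).$$
The complex in parentheses has weight zero, so it lives on $M\times_U\wt\X_U$. Define $\Phi'$ in the same way from $M'$ and $V'$.

\begin{prop}\label{inv}
$\Phi=\Phi'$.
\end{prop}

\begin{proof}
Put $u=[\wt V^\vee]\cdot\nu^*[\nu_*\CO]^{-1}\in K^0(\wt\X_U)$. By the projection formula, $Rp_*(V^\vee\otimes F)$ has class $Rp_*(u\cdot\wt F)$. By \eqref{same}, the same $u$ serves for $V'$. Since $\sum_n\Sym^n$ takes sums to products, $\Phi$ and $\Phi'$ are the values at $u$ of two polynomial functions on $K^0(\wt\X_U)$. It suffices to compare these functions at the class of a vector bundle $\mathcal E$.

Consider the scheme
$$\mathcal Z=\wt\D\times_T\Sym^n(\wt\D/T)\times_T(\wt\D\cap C')^{n+1},$$
where the power is taken over $T$. On $M\times_T\mathcal Z$, let $\mathcal P$ be the external product of the following sheaves: $\wt F$; the $\mathfrak S_n$-invariants of $(\mathcal E\otimes\wt F)^{\boxtimes n}$; and $n+1$ copies of $\mathcal B$, viewed as a module on $\wt\D\cap C'$. All the factors are flat over the moduli space. By the K\"unneth formula, the value of the first function at $\mathcal E$ is the pushforward to $\wt\X_U$ of $\sum(-1)^i[\mathcal F_i]$, where $\mathcal F_i=R^i\mathrm{pr}_{\mathcal Z*}\mathcal P$. Define $\mathcal P'$ and $\mathcal F_i'$ likewise.

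\'Etale locally on $T$ there is an equivalence $\theta$ between the two gerbes on $\D$, and it identifies $M$ with $M'$. Both gerbes are trivialized on $\wt\D$. So $\theta$ gives a $\mu_N$-torsor on $\wt\D$, and the two universal sheaves $\wt F$ differ by the associated line bundle. Its external product over the factors of $\mathcal Z$, with inverses on the last $n+1$ factors, is a $\mu_N$-torsor $\mathcal N_\theta$ on $\mathcal Z$. We have a canonical isomorphism $\mathcal P'\simeq\mathcal P\otimes\mathcal N_\theta$.

Thus a pair consisting of $\theta$ and a local trivialization of $\mathcal N_\theta$ gives a local isomorphism $\mathcal F_i\simeq\mathcal F_i'$, compatibly with composition. The self-equivalences of a gerbe are $\mu_N$-torsors. So the isomorphism classes of pairs in which $\theta$ is a self-equivalence define a sheaf $\mathcal G$ of $\Z/N$-modules on $\mathcal Z$, which acts on $\mathcal F_i$. The pairs relating $\alpha$ to $\alpha'$ define a $\mathcal G$-torsor $\mathcal T$, and $\mathcal F_i'\simeq\mathcal F_i^{\mathcal T}$. Now apply Lemma \ref{dev}.
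\end{proof}

\section{Proof of Theorem \ref{C}}

Let $I_b\subset\Pic(X_b)\otimes\Q$ be the subspace of classes that die in $\CH^2(\X_U)\otimes\Q$ for some $U$. Since $X_b$ is a principal divisor, $I_b$ contains the restriction of every line bundle on $\X_U$. So it contains $\Lambda$. It also contains $\Pic^0(X_b)$, because the relative $\Pic^0$ is smooth. It remains to show, when $\Gamma_b\ne0$ and $\rho_b$ is large, that $I_b$ contains the class $\lambda$ of \S\ref{lattice} for each choice of $v$.

By Proposition \ref{locus}, after shrinking $U$, the complex $Rp_*(V'^\vee\otimes F)$ is a bundle of rank $r$ placed in degree one. Its $(r+1)$-st symmetric power is a shift of the $(r+1)$-st exterior power of that bundle, which is zero. So $\Phi'=0$, and Proposition \ref{inv} gives
$$\Phi=0 .$$

We now compute $\Phi$ directly. Represent $Rp_*(V^\vee\otimes F)$ by a complex of bundles $E^0\to E^1$, whose ranks differ by $r$. In the bundle $\mathbb P(E^0)$ of lines, $Y$ is the zero scheme of a section of $E^1(1)$. Twist the Koszul complex of this section by $\CO(-1)$ and push it forward. Term by term, this gives the class of $\Sym^{r+1}(E^0\to E^1)$, up to a sign and a line bundle.

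Near $Y$, the space $\mathbb P(E^0)$ is smooth over $T$. Each $Y_i$ is a section over a principal divisor of $T$, so it is regularly embedded. By the excess intersection formula, the Koszul complex contributes $\lambda_{-1}(\mathcal E_i^\vee)\cdot[\CO_{Y_i}]$, where $\mathcal E_i$ is the quotient of $E^1(1)$ by the normal bundle of $Y_i$.

On $(Y_i)_{\rm red}=T_b$, take $F=A_i|_\D$, so that $[F]=[A_i]-[A_i(-L)\boxtimes\CO(-1)]$. The relative tangent bundle of $M$ over $T$ has class $1-Rp_*\CO_\D$. Therefore
\begin{align*}
[\mathcal E_i]&=\big(1-Rp_*(V^\vee\otimes A_i|_\D)\big)-\big(1-Rp_*\CO_\D\big)-1\\
&=-Rp_*(J_i^\vee\otimes A_i|_\D)-1\\
&=\chi(J_i^\vee\otimes A_i(-L))\,[\CO(-1)]-\chi(J_i^\vee\otimes A_i)-1 .
\end{align*}
By the choice of $m$,
$$\chi(J_i^\vee\otimes A_i)=(1-q)-\chi(\CO_{X_b})=-p_g .$$
\emph{Since $p_g=1$, the trivial summands cancel}, and $[\mathcal E_i]=(r-g)[\CO(-1)]$. For larger $p_g$, a trivial summand would remain and the contribution would vanish.

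Since $\dim T_b=r-g+1$, the contribution of $Y_i$ is $(-1)^{r-g}k_i$ times the class of a line, plus a multiple of the class of a point. Tensor it with $\wt F\otimes\mathcal B^{\otimes(n+1)}$ and push forward. Writing $\iota$ for the inclusion of the fiber over $b$, we get
$$0=\pm\Phi=\iota_*\sum_i\Big(w_i[\wt A_i]+w_i'\big([\wt A_i]-[\wt A_i(-L)]\big)\Big).$$
Here the sum is nonempty and $w_i=k_i(\operatorname{rk}\mathcal B)^{n+1}>0$.

The fiber has trivial normal bundle, so $\iota_*$ commutes with the Chern character. Take the codimension two part and apply $\nu_*$. This shows that $\sum w_ic_1(A_i)\in I_b$. By \eqref{opt}, each $c_1(A_i)$ is congruent to $\lambda$ modulo $\Lambda\otimes\Q$. Hence $\lambda\in I_b$. \qed

\section{Proof of Theorems \ref{A} and \ref{B}}

\subsection{Families over a curve}
Suppose first that $S=B$ is a curve. Let $\mathcal H$ be the bundle with fibers $H^{1,1}(X_s,\R)$. Following Green \cite[\S5.3.4]{Vo}, we observe that the pairs $(b,\lambda)$ with $\lambda\in\NS(X_b)\otimes\Q$ are dense in $\mathcal H$.

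To see this, let $\omega_s$ generate $H^{2,0}(X_s)$ over a disk. A flat real class $\lambda$ has type $(1,1)$ at the zeros of the holomorphic function $s\mapsto\lambda\cdot\omega_s$. As the period map is not constant, the classes for which this function vanishes identically form a proper subspace of each $\mathcal H_s$. For any other $\lambda\in\mathcal H_s$, Hurwitz's theorem gives a zero near $s$ for every nearby rational class. That class is algebraic there, by the Lefschetz $(1,1)$ theorem.

Now consider connected \'etale $B'\to B$, with families of cycles $\xi_1,\dots,\xi_d$ over $B'$ whose regulators are linearly independent at some point. Take $d$ maximal. The regulators span a subbundle $\mathcal W\subset\mathcal H$ over a disk in $B'$. We may choose the disk to avoid the exceptional points of Theorem \ref{C}.

Let $b$ lie in this disk, and let $\lambda\in\NS(X_b)$. Theorem \ref{C} and Proposition \ref{log} give a family $\xi$, over a punctured \'etale neighborhood of $b$ in $B'$, such that $r_{2,1}(\xi_s)/\log|t(s)|$ tends to a nonzero multiple of $\lambda$. By the maximality of $d$, we have $r_{2,1}(\xi_s)\in\mathcal W_s$ near $b$. Hence $\lambda\in\mathcal W_b$. By density, $\mathcal W=\mathcal H$. So the Hodge-$\D$-conjecture holds over a nonempty open subset of $B$.

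\subsection{Proof of Theorem \ref{A}}
Choose a smooth curve $B\subset S$ through a very general point, along which the period map is not constant. All but countably many of its points are very general in $S$. By the previous step, some very general fiber carries cycles whose regulators form a basis of $H^{1,1}$.

These cycles spread out over a smooth $S$-scheme. Cutting by hyperplanes, we may take that scheme to be connected and \'etale over $S$. The determinant of the regulators is then real analytic and not identically zero. Over a dense Zariski open $S^\circ\subset S$, the cover is finite. The sum of the squares of the determinant over its sheets is a nonzero real analytic section on $S^\circ$. The conjecture holds wherever this section does not vanish. \qed

\subsection{Proof of Theorem \ref{B}}
Keep the curve $B$, and let $\Lambda$ be its generic N\'eron--Severi group. Suppose that $\xi_1,\dots,\xi_{n-1}$ are families over a connected \'etale $B'\to B$, whose regulators are linearly independent as sections of $\mathcal H/(\Lambda\otimes\R)$. By density, some nonexceptional $b\in B'$ has a divisor class outside $\Lambda\otimes\Q$. Theorem \ref{C} and Proposition \ref{log} give a family $\xi_n$ whose section is unbounded at $b$. It is therefore independent of the others. So such collections exist for every $n$.

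Each nonzero integral combination of the $n$ sections vanishes on a nowhere dense set. By Baire's theorem, there is a very general $s$, with $\NS(X_s)\otimes\Q=\Lambda\otimes\Q$, at which none of them vanishes. Decomposable classes have regulator in $\NS(X_s)\otimes\R$. Hence $\CH^2_{\rm ind}(X_s,1)$ has rank at least $n$. Any two very general fibers are conjugate under an automorphism of $\C$, so this rank does not depend on the very general point $s$. It is therefore infinite. \qed

\end{document}
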